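# The largest winding number of planar random walk and Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\theta_n(z)$ be the angle swept around a face $z$ of the square lattice by the first $n$ steps of a simple random walk. We prove that almost surely $\max_z\theta_n(z)\sim(\log n)^2/\pi$, and we find the growth exponent of the number of faces that achieve a given fraction of this maximum. For planar Brownian motion we show that the largest hole of index at least $k$ has size $\exp(-(\pi+o(1))\sqrt k)$.

## 1. Introduction

This paper determines how many times a planar random walk winds around a point when the point is chosen after the path has been drawn. Let $S$ be simple random walk on $\mathbb Z^2\subset\mathbb C$, started at $0$ and interpolated linearly. Identify the faces of the lattice with their centers $\mathbb F=\mathbb Z^2+(\frac12,\frac12)$. For $z\in\mathbb F$, let $\theta_n(z)$ be the change in a continuous determination of $\arg(S-z)$ between times $0$ and $n$. We show that almost surely
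$$
\lim_{n\to\infty}\frac{\max_{z\in\mathbb F}\theta_n(z)}{(\log n)^2}
=\lim_{n\to\infty}\frac{\max_{z\in\mathbb F}|\theta_n(z)|}{(\log n)^2}=\frac1\pi. \tag{1.1}
$$
The largest number of full turns is therefore asymptotic to $(\log n)^2/(2\pi^2)$. We also show that for each $0<a<1$, almost surely
$$
\#\Big\{z\in\mathbb F:\ \theta_n(z)\ge \frac a\pi(\log n)^2\Big\}=n^{1-a+o(1)}. \tag{1.2}
$$

The windings of a planar Brownian motion $B$ are unbounded, so there we ask how large a region of high winding can be. Close up $B[0,1]$ with the segment from $B_1$ to $B_0$, and call the bounded components of the complement *holes*. The closed curve has a constant index, or winding number, on each hole. Let $\mathcal I(\varepsilon)$ be the supremum of the indices of holes containing a disk of radius $\varepsilon$, and $\mathcal J(\varepsilon)$ the same supremum over holes of diameter at least $\varepsilon$. We prove that almost surely
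$$
\lim_{\varepsilon\to0}\frac{\mathcal I(\varepsilon)}{(\log\varepsilon)^2}
=\lim_{\varepsilon\to0}\frac{\mathcal J(\varepsilon)}{(\log\varepsilon)^2}=\frac1{\pi^2}. \tag{1.3}
$$
Equivalently, the largest inradius and the largest diameter among holes of index at least $k$ are both $\exp(-(\pi+o(1))\sqrt k)$. Substituting $\varepsilon=n^{-1/2}$ in (1.3) gives only half the number of turns found in (1.1). The reason is that a face acts as a reflecting center of winding, while a hole acts as an absorbing one. For a fixed center this distinction is familiar [5, 12].

Winding around a fixed point has been studied since Spitzer [16]. For random walk, Bélisle [1] showed that $2\theta_n(z)/\log n$ converges to the hyperbolic secant law, and maxima over time were considered in [2, 15]. Werner [17] studied the Brownian winding as a function of the center and showed that the set of points of index $k$ has area asymptotic to $1/(2\pi k^2)$; see [13, 18] for refinements. On the lattice, Schapira and Young [14] found the asymptotics of the expected total absolute index, and Budd [3] obtained exact formulas for the expected number of faces of given index under a closed walk. Budd's formulas suggest the constant in (1.1), but they do not describe the joint behavior at different faces.

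Maximizing over the center is the analogue, for windings, of the Erdős–Taylor problem on the most visited site [6], solved by Dembo, Peres, Rosen and Zeitouni [4]. We do not know of a place where the winding problem is recorded as a conjecture, nor of an earlier determination of the order of growth in (1.1) or (1.3). We treat only the leading order.

The upper bounds are first moment estimates. For the lower bounds we use a multiscale second moment argument in the tradition of [4, 11], with a bounded number of scales as in [7], and then amplify by independent trials. The main step is a change of measure that makes the walk circle a given face. Under this measure the time spent at different logarithmic distances from the face follows a squared sine profile, but the relative entropy is spread *uniformly* over those distances. This makes the first moment bound sharp. We define good faces directly through this entropy, so that the two-point estimate reduces to a product of two nearly orthogonal martingales.

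Section 2 treats the random walk and proves (1.1) and (1.2). Section 3 proves (1.3). In both sections the results are first deduced from two lemmas, whose proofs come last.

## 2. Extreme windings of the random walk

We write $D(z,r)$ for an open disk and $\theta_{[s,t]}(z)$ for the angle swept around $z$ during $[s,t]$. Constants $c,C$ may depend on parameters that have been fixed, but not on the scale or on the positions of points. Two elementary facts will be used repeatedly.

**(W1)** If a path avoids $z$ and lies in a closed half-plane whose interior does not contain $z$, then its winding angle around $z$ is at most $\pi$ in absolute value.

**(W2)** If a path avoids $D(z,r)$, then moving each of its points continuously by at most $r/2$, or moving $z$ by at most $r/2$, changes the winding angle by at most $\pi/3$.

### 2.1. Showing that $1/\pi$ is an upper bound

We need a tail estimate that is uniform in the starting point.

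**Lemma 2.1.** *Fix $0<\gamma\le\frac12$, and let $\zeta_z$ be the first integer time at which $|S-z|\ge4R$. For all large $R$, all $z\in\mathbb F$, $x\in\mathbb Z^2$ and $u>0$,*
$$
\mathbb P^x\Big(\max_{k\le\zeta_z}|\theta_k(z)|\ge u\Big)\le C\exp\Big(-\frac{(1-\gamma)\pi u}{2\log R}\Big).
$$

Let $n$ run through the powers of $2$ and take $R=\sqrt n\log n$. The walk leaves $D(0,R)$ by time $n$ with probability at most $Ce^{-c(\log n)^2}$, so almost surely this happens for only finitely many such $n$. When it does not happen, faces outside $D(0,R)$ have winding at most $\pi$ by (W1), and faces inside have $\zeta_z>n$.

For $a>0$, let $U_n$ count the faces $z\in D(0,R)$ with
$$
\max_{k\le\zeta_z}|\theta_k(z)|\ge\frac a\pi(\log(n/2))^2 .
$$
Lemma 2.1 gives $\mathbb EU_n\le n^{1-(1-\gamma)a+o(1)}$. By Markov's inequality and Borel–Cantelli, eventually $U_n\le n^{1-(1-\gamma)a+\gamma}$. For every $m\in[n/2,n]$, the number of faces with $|\theta_m(z)|\ge\frac a\pi(\log m)^2$ is then at most $U_n$.

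Letting $\gamma\to0$ gives the upper bound in (1.2). If $a>1$ and $\gamma$ is small, then eventually $U_n=0$, which gives the upper bounds in (1.1).

### 2.2. Showing that $1/\pi$ is a lower bound

Write $L=\log R$ and $\Lambda=\mathbb F\cap[R/16,R/8]^2$, and let $\zeta$ be the first integer time at which $|S|\ge R$. The next lemma is the central estimate. Part (b) will be used in Section 3.

**Lemma 2.2.** *Fix $0<a<1$ and $\delta>0$. For all large $R$, each of the following events has probability at least $R^{-\delta}$.*

*(a) At least $R^{2-2a-\delta}$ faces $z\in\Lambda$ satisfy $\theta_\zeta(z)\ge(4a/\pi-\delta)L^2$.*

*(b) For some $z\in\Lambda$ and $k<\zeta$, the path $S[0,k]$ avoids $D(z,\sqrt R/3)$ and $\theta_k(z)\ge(a/(2\pi)-\delta)L^2$.*

Fix $a$ and $\delta<\frac14$. Let $n$ be a power of $2$, and put $R=\lfloor n^{1/(2+6\delta)}\rfloor$ and $J=\lceil R^{2\delta}\rceil$. Let $T_i$ be the hitting time of the line $\{\operatorname{Re}x=iR\}$. For $0\le i<J$, *trial $i$* is the walk from time $T_i$ until it leaves $D(S_{T_i},R)$. It ends no later than $T_{i+1}$, so after translation the trials are independent and identically distributed.

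Call a trial successful if its translate satisfies (a). All trials fail with probability at most $e^{-R^\delta}$. The reflection principle gives
$$
\mathbb P(T_J>n)\le CJR/\sqrt n\le CR^{-\delta}.
$$

Let $T$ be the time at which the first successful trial ends, and let $\mathcal Z$ be the set of faces it provides. These faces lie to the right of the whole path preceding that trial. By (W1), that part of the path changes their winding by at most $\pi$.

Now condition on the walk up to $T$, on the event $\{T\le n\}$. Apply Lemma 2.1 with $\gamma=\frac12$ and radius $\sqrt n\log n$, whose logarithm is at most $2L$. For each $z\in\mathcal Z$,
$$
\max_{T\le m\le2n}|\theta_{[T,m]}(z)|\le\delta L^2
$$
except with conditional probability $CR^{-\delta/3}$. By Markov's inequality, this bound holds for at least half of $\mathcal Z$, again except with probability $CR^{-\delta/3}$.

All these error probabilities are summable over powers of $2$. Hence almost surely, for all large $n$, there are at least $\frac12R^{2-2a-\delta}$ faces with
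$$
\theta_m(z)\ge(4a/\pi-2\delta)L^2-\pi\qquad\text{for all }m\in[n,2n].
$$
Recall that $L\sim(\log n)/(2+6\delta)$. Letting $\delta\to0$, we see that for $a'<a$ at least $m^{1-a-o(1)}$ faces have $\theta_m(z)\ge\frac{a'}\pi(\log m)^2$. Letting $a\downarrow a'$ proves (1.2), and then $a'\uparrow1$ proves (1.1).

### 2.3. Proof of Lemma 2.1

Fix $z\in\mathbb F$ and write $r=r(x)=|x-z|$, so that $r\ge2^{-1/2}$ on $\mathbb Z^2$. Let $v$ range over the four unit steps, let $\langle\cdot\rangle$ denote the average over $v$, and put $\Delta f=f(x+v)-f(x)$. We first replace the winding angle by a martingale.

**Lemma 2.3.** *There is a function $\omega(x,v)$ with $\langle\omega\rangle=0$ and*
$$
\omega(x,v)=v\cdot\nabla\arg(x-z)+O(r^{-2}),
$$
*whose sum along any nearest-neighbor path differs from the winding angle around $z$ by at most an absolute constant.*

*Proof.* The potential kernel $\mathfrak a$ of the walk satisfies $\langle\Delta\mathfrak a\rangle=\mathbf 1_{\{0\}}$ and
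$$
\mathfrak a(y)=\tfrac2\pi\log|y|+\text{const}+O(|y|^{-2});
$$
see [9, Section 4.4]. Let $f_+$ and $f_-$ be the faces to the right and left of the edge from $x$ to $x+v$, and set
$$
\omega(x,v)=\tfrac\pi2\big(\mathfrak a(f_+-z)-\mathfrak a(f_--z)\big).
$$
The sum over the four edges leaving $x$ telescopes to zero. The stated approximation follows from the expansion of $\mathfrak a$.

The counterclockwise sum of $\omega$ around a face $f$ is $2\pi\mathbf 1_{\{f=z\}}$, and the same is true of the angle increments. Their difference is therefore $\Delta g$ for some $g:\mathbb Z^2\to\mathbb R$, and $\Delta g=O(r^{-2})$. Summing along a lattice path that follows a ray from $z$ shows that $g$ has bounded oscillation. ∎

Put $\eta(x,v)=v\cdot\nabla\log r$. Then $|\omega|+|\eta|\le C/r$, $\langle\eta\rangle=0$, and
$$
\langle\eta^2\rangle=\frac1{2r^2},\qquad
\langle\omega^2\rangle=\frac1{2r^2}+O(r^{-3}),\qquad
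\langle\omega\eta\rangle=O(r^{-3}). \tag{2.1}
$$
Since $\log r$ is harmonic, Taylor's formula gives
$$
\Delta\log r=\eta+O(r^{-2}),\qquad\langle\Delta\log r\rangle=O(r^{-4}). \tag{2.2}
$$
We also use $\rho=\frac12\log(r^2+C_0^2)$, where $C_0$ is a large absolute constant. Its Laplacian is $2C_0^2(r^2+C_0^2)^{-2}$, and its fourth derivatives are $O((r^2+C_0^2)^{-2})$ uniformly in $C_0$. Thus, once $C_0$ is fixed large enough,
$$
\rho\ge0,\qquad\Delta\rho=\eta+O(r^{-2}),\qquad\langle\Delta\rho\rangle\ge cr^{-4}. \tag{2.3}
$$

Now let $L=\log R$ and set
$$
\lambda=\frac{(1-\gamma)\pi}{2L},\qquad
\nu=\frac{(1-\gamma/2)\pi}{2L},\qquad
\varphi=\nu\rho+\frac{\gamma\pi}8 .
$$
For large $R$, both $\sin\varphi$ and $\cos\varphi$ are at least $c>0$ on $\{r\le4R+1\}$. For $r<4R$, Taylor's formula with (2.1) and (2.3) yields
$$
\begin{aligned}
\big\langle e^{\pm\lambda\omega}\cos\varphi(x+v)\big\rangle-\cos\varphi(x)
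&=-\nu\sin\varphi\,\langle\Delta\rho\rangle-\frac{\nu^2-\lambda^2}{4r^2}\cos\varphi+O(L^{-2}r^{-3})\\
&\le-c\big(L^{-1}r^{-4}+L^{-2}r^{-2}\big)+CL^{-2}r^{-3}.
\end{aligned}
$$
The last expression is negative for large $L$, because $L^{-1}r^{-4}+L^{-2}r^{-2}\ge2L^{-3/2}r^{-3}$.

Let $\Omega_k$ be the sum of $\omega$ over the first $k$ steps. We have shown that $e^{\pm\lambda\Omega_k}\cos\varphi(S_k)$, stopped at $\zeta_z$, are positive supermartingales with initial value at most $1$. The maximal inequality and Lemma 2.3 prove Lemma 2.1. ∎

### 2.4. Proof of Lemma 2.2

We prove both parts together, using the following data.

- For (a): $\beta=0$, $\mu=\pi/2$ and $h(t)=\cos\mu t$.
- For (b): $\beta=\frac12$, $\mu=2\pi$ and $h(t)=\sin\mu(t-\frac12)$.

These formulas define $h$ on $[\beta,1]$, and we set $h=0$ elsewhere. In both cases $h^2$ has average $\frac12$ over $[\beta,1]$, and on that interval
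$$
h''=-\mu^2h,\qquad(h')^2+\mu^2h^2=\mu^2. \tag{2.4}
$$
Put $b=2a(1-\beta)$ and $\kappa=2b/\mu^2$.

For $z\in\Lambda$, let $t(x)=\log(2r(x))/L>0$. Where $h(t)>0$, define
$$
\sigma(x)=\frac1{2L^2r^2h(t)^2},\qquad
\xi(x,v)=\frac1L\Big(\mu\,\omega+\frac{h'(t)}{h(t)}\,\eta\Big).
$$
A subscript $k$ means evaluation at $x=S_k$ and $v=S_{k+1}-S_k$. Our choice of $\Lambda$ ensures that $h(t_0)\ge c/L$. Let
$$
\tau=\min\Big\{k:\ h(t_k)\le L^{-2}\ \text{ or }\ \sum_{i<k}\sigma_i\ge\kappa L\Big\}.
$$
At a site with $h\ge L^{-2}/2$, either $h\ge2^{-1/2}$ or $r\ge\sqrt R/2$. Hence at such sites, for every fixed $p$,
$$
h^{-p}\le C_p\,r^{1/2}. \tag{2.5}
$$
It follows that before time $\tau$ we have $|\xi|\le C\sqrt\sigma\le C/L$, and each step changes $h$ by a factor $1+O(1/L)$. Consequently
$$
h(t_k)\ge\tfrac12L^{-2}\ \text{ and }\ \tfrac12R^\beta<r_k<\tfrac12R\quad(k\le\tau),
\qquad\sum_{k<\tau}\sigma_k\le\kappa L+1. \tag{2.6}
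$$
In particular $\tau<\zeta$. Also $\tau$ is bounded, since $\sigma_k\ge cL^{-2}R^{-2}$.

Let $\mathbb Q_z$ be the law under which the walk takes the step $v$ with probability $(1+\xi)/4$ before time $\tau$, and moves as a simple random walk afterwards. This is a probability law because $\langle\xi\rangle=0$. Define
$$
A_z(s)=\sum_{k<\tau}\mathbf 1_{\{t_k\le s\}}\log(1+\xi_k),\qquad 0\le s\le1.
$$
Then $d\mathbb Q_z/d\mathbb P=e^{A_z(1)}$. The next lemma says that this log-likelihood is spread evenly over the scales.

**Lemma 2.4.** *For each $s\in[0,1]$, in $\mathbb Q_z$-probability and uniformly in $z\in\Lambda$, as $R\to\infty$,*
$$
\frac{A_z(s)}L\to2a(s-\beta)_+,\qquad\frac{\theta_\tau(z)}{L^2}\to\frac b\mu .
$$

*Proof.* All expectations are under $\mathbb Q_z$, all sums run over $k<\tau$, and $\mathbb E_k$ denotes conditional expectation given the first $k$ steps. Lattice errors will be bounded in terms of $\chi=L^{-2}r^{-5/2}$.

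*Step 1: the total error.* By (2.3),
$$
\mathbb E_k\Delta\rho=\langle(1+\xi)\Delta\rho\rangle\ge cr_k^{-4}-CL\sigma_k .
$$
Since $0\le\rho\le2L$ up to time $\tau$, summing and using (2.6) gives $\mathbb E\sum r_k^{-4}\le CL^2$. Separating the cases $r\le\sqrt L$ and $r>\sqrt L$ shows that $\chi\le L^{-5/4}r^{-4}+2L^{-1/4}\sigma$. Hence
$$
\mathbb E\sum\chi_k\le CL^{3/4}. \tag{2.7}
$$

*Step 2: the radial generator.* Let $g$ be smooth on $(\beta,1)$, with its first three derivatives bounded by $Ch^{-p}$ for some $p$. In case (a), assume also that $|g'(t)|\le Ct$ for $t\le\frac12$. We claim that
$$
\mathbb E_k\big[g(t_{k+1})-g(t_k)\big]=\tfrac12(h^2g')'(t_k)\,\sigma_k+O(\chi_k). \tag{2.8}
$$
Indeed, (2.1) and (2.2) give
$$
\begin{aligned}
\langle(1+\xi)\Delta t\rangle&=hh'\sigma+O(L^{-2}h^{-1}r^{-3})+O(L^{-1}r^{-4}),\\
\langle(1+\xi)(\Delta t)^2\rangle&=h^2\sigma+O(L^{-2}h^{-1}r^{-3}).
\end{aligned}
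$$
Expand $g$ to second order. By (2.5), the remainder and the contributions of the terms $O(L^{-2}h^{-1}r^{-3})$ are $O(\chi)$. The remaining error is $O(|g'|L^{-1}r^{-4})$. This is $O(\chi)$ when $t>\frac12$, since then $r>\sqrt R/2$. It is also $O(\chi)$ when $t\le\frac12$, since then $|g'|\le C\log(2r)/L$. This proves (2.8).

*Step 3: the boundary is not reached.* Take $g=1/h$, for which $\frac12(h^2g')'=\frac12\mu^2h$ by (2.4). Then (2.6)–(2.8) give $\mathbb E[1/h(t_\tau)]\le CL$. So $h(t_\tau)\le L^{-2}$ has probability $O(1/L)$, and outside this event $\sum\sigma_k=\kappa L+O(1)$.

*Step 4: equidistribution.* Let $F$ be smooth on $[\beta,1]$ with integral zero, and choose $g$ with
$$
g(\tfrac34)=0,\qquad g'(t)=\frac2{h(t)^2}\int_\beta^tF .
$$
The integral is $O(\min(t-\beta,1-t))$. Thus Step 2 applies, $|g'|\le C/h$, and $|g(t_k)|\le C\log L$ for $k\le\tau$. Moreover $\frac12(h^2g')'=F$.

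The increments of $g(t_k)$ are $O(\sqrt{\sigma_k})$, so the martingale part of $g(t_\tau)$ has variance $O(L)$. By (2.7) and (2.8), $\mathbb E|\sum F(t_k)\sigma_k|\le CL^{3/4}$. Together with Step 3, this gives, for every smooth $F$,
$$
\frac1L\sum F(t_k)\sigma_k\to\frac\kappa{1-\beta}\int_\beta^1F\qquad\text{in probability.} \tag{2.9}
$$
Approximation from above and below extends (2.9) to indicators of intervals.

*Step 5: entropy and winding.* By (2.1), (2.4) and (2.5), we have $\langle\xi^2\rangle=\mu^2\sigma+O(\chi)$ and $|\xi|^3=O(\chi)$. Therefore
$$
\begin{aligned}
\mathbb E_k\log(1+\xi_k)&=\langle(1+\xi)\log(1+\xi)\rangle=\tfrac12\mu^2\sigma_k+O(\chi_k),\\
\mathbb E_k[\omega_k/L]&=\langle\xi\omega\rangle/L=\mu h(t_k)^2\sigma_k+O(\chi_k).
\end{aligned}
$$
Both $\log(1+\xi_k)$ and $\omega_k/L$ are $O(\sqrt{\sigma_k})$. The martingale parts of $A_z(s)$ and $\sum\omega_k/L$ thus have variance $O(L)$.

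Apply (2.9) with $F=\mathbf 1_{\{t\le s\}}$ and with $F=h^2$, and use (2.7) and Lemma 2.3. The two limits are
$$
\frac{\mu^2\kappa}{2(1-\beta)}(s-\beta)_+=2a(s-\beta)_+
\qquad\text{and}\qquad\frac{\mu\kappa}2=\frac b\mu .
$$
This proves the lemma. ∎

We next show that the tilt around one face is nearly orthogonal to the small-scale part of the tilt around another.

**Lemma 2.5.** *Fix $\gamma>0$. For all large $R$, if $z,w\in\Lambda$ and $s\in[0,1]$ satisfy $|z-w|\ge R^{s+\gamma}$, then under $\mathbb P$,*
$$
\mathbb E\exp\big(A_z(1)+A_w(s)\big)\le e .
$$

*Proof.* Superscripts indicate the center. Put
$$
\xi'_k=\xi^z_k\mathbf 1_{\{k<\tau^z\}},\qquad
\xi''_k=\xi^w_k\mathbf 1_{\{k<\tau^w,\ t^w_k\le s\}},\qquad
q_k=\mathbb E_k[\xi'_k\xi''_k].
$$
Both $\xi'_k$ and $\xi''_k$ have conditional mean zero. When $t^w_k\le s$, we have $r^w_k\le R^s/2$, and hence $r^z_k\ge R^\gamma r^w_k$. Also $|\xi'_k|\le CL/r^z_k$, by (2.6). Therefore
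$$
|q_k|\le CL^2R^{-\gamma}\sigma^w_k\mathbf 1_{\{k<\tau^w\}},
\qquad\sum_k|q_k|\le CL^3R^{-\gamma}\le\tfrac12 .
$$
The partial products of $(1+\xi'_k)(1+\xi''_k)/(1+q_k)$ form a positive martingale of mean one, which is constant after a bounded time. Since $\prod_k(1+q_k)\le e$, the claim follows. ∎

We can now prove Lemma 2.2. Fix an integer $K>10/\delta$ with $K\ge2$, and let $\gamma=1/K$. Let $G_z$ be the event that
$$
|A_z(j\gamma)-2a(j\gamma-\beta)_+L|\le\gamma L\quad(0\le j\le K),
\qquad\theta_{\tau^z}(z)\ge(b/\mu-\gamma)L^2 .
$$
In case (a), we also require that $|\theta_{[\tau^z,\zeta]}(z)|\le\gamma L^2$.

By Lemma 2.4, and by Lemma 2.1 applied after time $\tau^z$, we have $\mathbb Q_z(G_z)\to1$ uniformly in $z$. Changing measure gives
$$
\tfrac12R^{-b-\gamma}\le\mathbb P(G_z)\le R^{-b+\gamma}. \tag{2.10}
$$
Thus $Z=\sum_{z\in\Lambda}\mathbf 1_{G_z}$ satisfies $\mathbb EZ\ge cR^{2-b-\gamma}$.

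Suppose that $R^{s+\gamma}\le|z-w|<R^{s+2\gamma}$, where $s=j\gamma$ and $0\le j\le K-2$. Lemma 2.5 and Markov's inequality give
$$
\mathbb P(G_z\cap G_w)\le eR^{-b-2a(s-\beta)_++2\gamma}.
$$
For each $z$ there are at most $CR^{2s+4\gamma}$ such $w$. Since $a<1$, the function $2s-2a(s-\beta)_+$ is increasing on $[0,1]$, and so is at most $2-b$. For the remaining pairs, which have $|z-w|<R^\gamma$, use (2.10). Altogether
$$
\mathbb EZ^2\le CR^{4-2b+6\gamma}.
$$
By the Paley–Zygmund inequality, for large $R$,
$$
\mathbb P\big(Z\ge\tfrac12\mathbb EZ\big)\ge cR^{-8\gamma}\ge R^{-\delta}.
$$

In case (a), $b=2a$ and $b/\mu=4a/\pi$, so this event implies the first assertion. In case (b), $b/\mu=a/(2\pi)$, and by (2.6) the path avoids $D(z,\sqrt R/3)$ up to time $\tau^z$. This gives the second assertion. ∎

## 3. Extreme windings of Brownian motion

From now on $\theta$ refers to $B$, and $L=\log(1/\varepsilon)$. At a point $z$ off the closed curve, $\theta_1(z)$ differs from $2\pi$ times the index by less than $\pi$.

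We use the skew-product representation [10, Chapter 7]. For $y\ne B_0$, put $H_t=\int_0^t|B_s-y|^{-2}\,ds$. Then
$$
\log|B_t-y|=X_{H_t},\qquad\theta_t(y)=Y_{H_t},
$$
where $X$ and $Y$ are linear Brownian motions, and $Y$ is independent of the radial process $|B-y|$, which determines $H$.

Suppose that $X$ starts at distance $x$ from an endpoint of an interval of length $\ell$, and that $0<\lambda\ell<\pi$. Its exit time $T$ from the interval satisfies
$$
\mathbb Ee^{\lambda^2T/2}=\frac{\cos\lambda(x-\ell/2)}{\cos(\lambda\ell/2)}. \tag{3.1}
$$
Take $\lambda=1/\ell$ and condition on the radial process. For an annulus about $y$ whose radii have ratio $e^\ell$, we obtain
$$
\mathbb P\big(|\theta_t(y)|\ge u\text{ at some time before }B\text{ leaves the annulus}\big)\le Ce^{-u/\ell}. \tag{3.2}
$$

The following two lemmas play the roles of Lemmas 2.1 and 2.2.

**Lemma 3.1.** *Fix $M\ge1$ and $0<\gamma<1$. For $4\varepsilon<|y|\le2M$, let $E_y(u)$ be the event that:*

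- *$B[0,1]\subset D(0,M)$ and $|B_1-y|>4\varepsilon$;*
- *some $z\in D(y,\varepsilon)$ with $|\theta_1(z)|\ge u$ is joined to $\partial D(y,4\varepsilon)$ by a curve disjoint from $B[0,1]$.*

*Then for small $\varepsilon$ and all $u>0$,*
$$
\mathbb P(E_y(u))\le C\exp\big(-(1-\gamma)\pi u/L\big).
$$

**Lemma 3.2.** *Fix $\delta>0$. For all small $r$ there is a finite set $\Lambda_r\subset D(0,\frac12)\cap\{\operatorname{Re}z\ge\frac1{32}\}$ such that the following has probability at least $r^\delta$. For some $z\in\Lambda_r$ and some time $s$ no later than the exit time of $D(0,1)$, the path $B[0,s]$ avoids $D(z,r)$ and*
$$
\theta_s(z)\ge\Big(\frac2\pi-\delta\Big)(\log r)^2 .
$$

We first deduce (1.3). Since $\mathcal I\le\mathcal J$, it suffices to bound $\mathcal J$ from above and $\mathcal I$ from below.

For the upper bound, suppose that $B[0,1]\subset D(0,M)$ and that some hole has index $k$ and diameter at least $100\varepsilon$. Being connected, the hole contains a point $z$ at distance more than $6\varepsilon$ from both $B_0$ and $B_1$. It also contains a curve from $z$ to the complement of $D(z,6\varepsilon)$. Hence $E_y(2\pi k-\pi)$ occurs for a point $y\in\varepsilon\mathbb Z^2$ nearest to $z$.

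For $\gamma<\frac13$, Lemma 3.1 and a union bound now give
$$
\mathbb P\Big(B[0,1]\subset D(0,M),\ \mathcal J(100\varepsilon)>\frac{1+3\gamma}{\pi^2}L^2\Big)
\le Ce^{2L-2(1-\gamma)(1+3\gamma)L}\le Ce^{-2\gamma L}.
$$
Apply Borel–Cantelli along integer values of $L$ and use the monotonicity of $\mathcal J$. Letting $\gamma\to0$ and $M\to\infty$ proves the upper bound.

For the lower bound we again use independent trials, but we must now make sure that the rest of the path misses the disk we find. Fix $0<\gamma<\frac1{10}$, put $d=1/L$, and let $T(x)$ be the hitting time of the line $\{\operatorname{Re}w=x\}$.

For $l\ge0$, *round $l$* is the time interval $[T(2ld),T((2l+2)d)]$. In it we start trials at the times
$$
T(2ld+i\varepsilon^\gamma),\qquad0\le i<\lfloor d\varepsilon^{-\gamma}\rfloor .
$$
Each trial lasts until $B$ has moved a distance $\varepsilon^\gamma$, so different trials do not overlap. A trial succeeds if, after translation and scaling by $\varepsilon^{-\gamma}$, it satisfies the event of Lemma 3.2 with $r=\varepsilon^{1-2\gamma}$ and $\delta=\gamma/2$. Each trial succeeds with probability at least $\varepsilon^{\gamma/2}$, so a round contains a success with probability tending to one.

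Let $s$ be the first time in the round at which a success is achieved. This is a stopping time. Let $z$ be a corresponding center, chosen by a fixed rule. The path before the successful trial lies in a half-plane at distance at least $\varepsilon^\gamma/32$ from $z$. Using (W1), we conclude that $B[0,s]$ avoids $D(z,\varepsilon^{1-\gamma})$ and that
$$
\theta_s(z)\ge\Big(\frac2\pi-\frac\gamma2\Big)(1-2\gamma)^2L^2-\pi. \tag{3.3}
$$

Call the round *good* if it contains a success and, from time $s$ to the end of the round, $B$ avoids $D(z,\varepsilon)$ and winds around $z$ by at most $L^{3/2}$ in absolute value. Conditionally on the path up to time $s$, we have three estimates.

- The path reaches $\partial D(z,1)$ before $\partial D(z,\varepsilon)$ with probability at least $\gamma$.
- It reaches $\partial D(z,1)$ before the round ends with probability $O(d)$, since it starts within $3d$ of the terminal line.
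- By (3.2), its winding exceeds $L^{3/2}$ in absolute value before it meets either circle with probability $O(e^{-\sqrt L})$.

Thus for large $L$ the rounds are independently good, each with probability at least $\gamma/2$.

Let $m=\lceil\sqrt L\rceil$. One of the first $m$ rounds is good, except with probability $(1-\gamma/2)^m$. These rounds are all complete by time $1$, except with probability $O(md)=O(L^{-1/2})$. We may also assume that $\sup_{t\le1}|B_t|\le L/3$, at a further cost of $O(e^{-cL^2})$.

At the end of the first good round, $B$ is at distance at least $d$ from the center $z$ of that round. Its subsequent chance of meeting $D(z,\varepsilon)$ before leaving $D(z,L)$ is at most
$$
\frac{\log(L/d)}{\log(L/\varepsilon)}\le\frac{2\log L}L .
$$
By (3.2), its further winding before leaving the annulus between these disks stays within $L^{3/2}$, except with probability $O(e^{-\sqrt L/2})$.

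Therefore, with probability $1-O(L^{-1/2})$, the whole path $B[0,1]$ avoids $D(z,\varepsilon)$, and $\theta_1(z)$ is at least the right side of (3.3) minus $2L^{3/2}$. Inside $D(z,\varepsilon/2)$ there is a disk of radius $\varepsilon/4$ that also misses the closing segment. By (W2), on this event
$$
2\pi\,\mathcal I(\varepsilon/4)\ge\Big(\frac2\pi-\frac\gamma2\Big)(1-2\gamma)^2L^2-O(L^{3/2}).
$$
Apply Borel–Cantelli along $L=j^3$, interpolate by monotonicity, and let $\gamma\to0$. This proves (1.3).

### 3.1. Proof of Lemma 3.1

Write $\mathcal D=D(y,4\varepsilon)$. Call an excursion of $B$ inside $\mathcal D$, from $\partial\mathcal D$ to itself, *deep* if it meets $\partial D(y,2\varepsilon)$. Let $W_m$ be the event that $|B_1-y|>4\varepsilon$, that $\sup_{t\le1}|B_t-y|<4M$, and that there are exactly $m$ deep excursions in $[0,1]$. Both $W_m$ and the time intervals of the deep excursions are determined by the radial process. On $W_m$, let $\theta^*$ be the total winding around $y$ during the $m+1$ complementary intervals of $[0,1]$.

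We claim that on $E_y(u)\cap W_m$,
$$
|\theta^*|\ge u-4\pi(m+1). \tag{3.4}
$$
Take the point $z$ and the curve from the definition of $E_y(u)$, and stop the curve at its first point $z'\in\partial\mathcal D$. Consider a deep excursion with endpoints $p,q\in\partial\mathcal D$. Its winding around a point $x$ of the curve depends continuously on $x$, and it equals $\arg(q-x)-\arg(p-x)$ modulo $2\pi$.

On $\overline{\mathcal D}\setminus\{p,q\}$, each of these two arguments has a continuous branch with values in an interval of length $\pi$. So the winding changes by at most $2\pi$ between $z$ and $z'$. At $z'$ it is at most $\pi$ in absolute value, by (W1). Each deep excursion therefore winds around $z$ by at most $3\pi$. On each complementary interval, the windings around $z$ and $y$ differ by at most $\pi/3$, by (W2). This proves (3.4).

Let $u_0=0$. For $i\ge1$, let $s_i$ be the first hit of $\partial D(y,2\varepsilon)$ after $u_{i-1}$, and let $u_i$ be the next exit time of $\mathcal D$. Let $O_i$ be the event that some curve joins $D(y,\varepsilon)$ to $\partial\mathcal D$ without meeting $B[s_i,u_i]$.

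With positive probability, $B[s_i,u_i]$ contains a loop that separates these two sets. By scaling and rotation invariance, the conditional probability of $O_i$ given the path up to $s_i$ is an absolute constant $p_0<1$. On $E_y(u)\cap W_m$, all of $O_1,\dots,O_m$ occur.

For $i\ge0$, let $V_i$ be the increment of $H$ from time $u_i$ until $|B-y|$ first leaves $(2\varepsilon,4M)$. Given the radial process, on $W_m$, the variable $\theta^*$ is a centered Gaussian with variance at most $V_0+\dots+V_m$. It is also conditionally independent of $O_1,\dots,O_m$, because these events involve only angular increments inside the deep excursions.

Put $\lambda=(1-\gamma)\pi/L$ and $\ell=\log(2M/\varepsilon)$. The strong Markov property and (3.1) give
$$
\begin{aligned}
\mathbb E\big[e^{\pm\lambda\theta^*};\,W_m\cap O_1\cap\dots\cap O_m\big]
&\le\mathbb E\Big[e^{\lambda^2(V_0+\dots+V_m)/2}\prod_{i=1}^m\mathbf 1_{O_i}\Big]\\
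&\le\frac1{\cos(\lambda\ell/2)}\Big(p_0\,\frac{\cos\lambda(\ell/2-\log2)}{\cos(\lambda\ell/2)}\Big)^m.
\end{aligned}
$$
As $\varepsilon\to0$, we have $\lambda\ell/2\to(1-\gamma)\pi/2$. The prefactor is therefore bounded, and the expression raised to the power $m$ tends to $p_0$. Using (3.4) and Markov's inequality,
$$
\mathbb P(E_y(u))\le Ce^{-\lambda u}\sum_{m\ge0}e^{4\pi\lambda(m+1)}(p_0+o(1))^m\le Ce^{-\lambda u}.
$$
This proves Lemma 3.1. ∎

### 3.2. Proof of Lemma 3.2

Define $R$ by $r=R^{-1/2}/12$. The two diagonal coordinates of $S$ are independent one-dimensional simple random walks, and we apply the Komlós–Major–Tusnády theorem [8] to each. This couples $S$ with a planar Brownian motion $\widetilde B$, of variance $t/2$ per coordinate, so that
$$
\sup_{t\le R^3}|S_t-\widetilde B_t|\le C\log R
$$
except with probability $O(R^{-3})$. Also $\mathbb P(\zeta>R^3)\le Ce^{-cR}$.

Apply Lemma 2.2(b) with parameters $a<1$ and $\delta'\in(0,1)$. With probability at least $\frac12R^{-\delta'}$, there are $z\in\Lambda$ and a time $k$ such that $\widetilde B[0,k]$ lies in $D(0,2R)$ and avoids $D(z,\sqrt R/6)$. By (W2), its winding around $z$ is at least
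$$
\Big(\frac a{2\pi}-\delta'\Big)(\log R)^2-\frac\pi3 .
$$
Scale space by $1/(2R)$, rescale time accordingly, and set $\Lambda_r=\Lambda/(2R)$. Since $\log R\sim2\log(1/r)$, choosing $a$ close to $1$ and $\delta'$ small proves the lemma. ∎
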